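# Bend-minimum Orthogonal Drawings of Plane Graphs in Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a plane graph with $n$ vertices and vertex degree at most four. We show that an embedding-preserving orthogonal drawing of $G$ with the minimum number of bends can be computed in $O(n)$ expected time on a word RAM. This settles the complexity of bend minimization in the fixed embedding setting, where the best published bound is $n\log^{O(1)}n$. The algorithm reduces a duality gap in $O(\log\log n)$ phases, each of which runs in sublinear time.

## 1 Introduction

In 1980 Storer [26] asked how hard it is to minimize the bends of a planar orthogonal drawing. For a plane 4-graph, that is, an embedded planar graph of degree at most four, Tamassia [28] reduced the question to minimum-cost flow and obtained $O(n^2\log n)$ time. Cornelsen and Karrenbauer [4] lowered this to $O(n^{3/2})$. Interior point methods have since given $n\log^{O(1)}n$ expected time, first for planar networks [9] and very recently for all networks [31].

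If the embedding may be changed, the problem is NP-hard [12] but tractable for degree three. In that case Didimo, Liotta, and Patrignani [8] gave a quadratic algorithm, later made linear together with Ortali [7]. For a fixed embedding, linear time is known for 3-graphs [22] and for series-parallel graphs [6]. Whether it is possible for all plane 4-graphs is a long-standing question, and it closes the list of open problems in [8].

**Contribution and outline.** We answer this question.

**Theorem 1.** *Let $G$ be an $n$-vertex plane 4-graph. A Las Vegas algorithm computes an embedding-preserving bend-minimum orthogonal drawing of $G$ in $O(n)$ expected time on a word RAM with $\Theta(\log n)$-bit words.*

The algorithm maintains a flow and a dual solution. When their gap is small, most parts of a planar division contribute nothing to it. We replace each such part by a much smaller *model*, which is exact only up to a polylogarithmic factor and only while little flow uses its costly paths. The model is exchanged for the real part when this condition fails. Repeated damped steps on the models turn a gap $n/s$ into a gap $n/s^{1+\Omega(1)}$.

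Several ingredients come from earlier work. We use the $\ell_1$ interior point method of Chen et al. [2] and the dynamic data structure of [1]; reacting when the flow on an arc becomes noticeable is also an idea of [1]. Our distance labels are related to the sparse substitutes of Subramanian [27] and to Thorup's oracles [30]. Exponential penalties on a congestion approximator are due to Sherman [25]. The new elements are the models, the way they are coupled and expanded, and a rounding procedure that rarely looks inside them. The hidden constants are very large.

Sec. 2 gives definitions and known results. Sec. 3 constructs the models, and Sec. 4 describes the algorithm. Sec. 5 lists open problems. Two implementation proofs are in the appendix.

## 2 Preliminaries

We assume that $G$ is connected and that $n$ is large. Non-integral numbers are stored with $O(\log n)$ bits.

**Flow formulation.** An *instance* consists of a simple plane triangulation $H$ with $O(n)$ triangles and a network $N$. The nodes of $N$ are the triangles and the edge midpoints of $H$. An arc joins each triangle to the midpoint of each of its sides. Every arc has an integer cost $c_e=O(1)$, and the two arcs at a midpoint have the same capacity $u_e\in\{1,\dots,9\}$.

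A *solution* is a circulation $x$ with $|x_e|\le u_e$, together with a node potential $y$. Put $c^y_e=c_e+y(\mathrm{tail}\,e)-y(\mathrm{head}\,e)$. The *gap* of the solution is
$$c\cdot x+\sum_e u_e|c^y_e|=\sum_e\bigl(u_e|c^y_e|+c^y_ex_e\bigr)\ \ge 0 .$$

**Lemma 1.** *In $O(n)$ time we can build an instance such that any integral solution of gap zero yields a bend-minimum drawing of $G$ in $O(n)$ time.*

*Proof.* In Tamassia's network [28], a vertex $v$ supplies $4-\deg v$ units and a face $f$ supplies $4-\deg f$ units, or $-4-\deg f$ if it is external. Flow goes from a vertex to an incident face for free, and between adjacent faces at unit cost.

Make all these connections undirected and of length one. Flow passing through a vertex can be moved onto at most two face-to-face connections at no extra cost. So the optimum increases by exactly $\sum_v(4-\deg v)$, and optimal flows convert back in linear time.

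The resulting graph is plane, and its faces have length three. Subdivide each edge into three unit edges. Inside each face add a 9-cycle and a center, and triangulate with edges of length 9. This gives a simple triangulation $H$, and no optimal flow uses a long edge.

Some flow with $O(1)$ units per edge meets the supplies. Root a spanning tree of $G$ at an external vertex, and root the complementary dual tree at the external face. Let every non-root vertex or face send one unit to each of the two endpoints and two faces of its parent edge. Let the root vertex send four units to the external face.

Orient both arcs that cross an edge of $H$ from left to right, and let their capacity be the length of the edge. One of them gets this flow value as its cost, and the other gets cost zero. Any other flow meeting the supplies is obtained by adding differences of a potential on the triangles. Hence minimizing $\sum u_e|c^y_e|$ solves the transshipment problem, and gap zero certifies the minimum. The optimum has $O(n)$ bends, so a drawing follows in linear time [28]. ∎

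Every circulation in $N$ is given by *heights* $h$ on the vertices of $H$: the flow across an edge is the difference of the heights of its ends. We use two facts.

**F1** If the gap is at most $n$, then $\sum_e|c^y_e|=O(n)$.

**F2** For $t$ uniform in $[0,1)$, the labels $\lfloor h+t\rfloor$ and $\lfloor y+t\rfloor$ give an integral solution with the same expected gap.

F1 is immediate. F2 holds because each difference is rounded up or down without bias.

**Patches.** A *patch* $P$ is a set of triangles that is connected through shared edges. Its *holes* are the components of the union of the other closed triangles; each hole is bounded by one closed walk. The *terminals* of $P$ are the midpoints of its boundary edges, and $N_P$ is the subnetwork inside $P$.

A flow $f$ in $N_P$ is conserved except at the terminals, and $\partial f$ is the vector of amounts entering there. It is *balanced* if the net amount entering through each hole is zero. Balanced flows correspond to heights on the surface obtained by gluing the triangles of $P$ along shared edges only.

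Fix $\sigma=\log^{\Theta(1)}n$, with a small exponent chosen last, and call the numbers $\sigma^{2^j}$ *levels*. Take the recursive division of Klein, Mozes, and Sommer [17] and split its regions into patches. In $O(n)$ time this gives nested partitions of $H$, one per level. A level-$r$ patch has $O(r)$ triangles and at most $\omega=O(1)$ holes. It has $O(\sqrt r)$ terminals, and the level has $O(n/\sqrt r)$ terminals in total.

Let $r_*=\log^{O(1)}n$ be a level large enough that $r_*^{1/4}$ exceeds all polylogarithmic overheads below. To solve a problem *directly* on a patch of size $O(r)$ means to use a strongly polynomial algorithm [29], in $r^{O(1)}$ time.

**Flow algorithms.** Minimum-cost flows and optimal potentials can be computed in almost-linear time for polynomially bounded data [1,2]. We also need the following two results.

**Theorem 2 [1].** *Consider a graph with $R^{\Theta(1)}$ arcs, whose lengths $\ell_e>0$ and gradients are polynomially bounded multiples of $R^{-O(1)}$. Let $\epsilon\ge R^{-O(1)}$. There are $\kappa=R^{-o(1)}$ and a deterministic data structure that maintains a circulation under arc updates and supports flow queries and* steps*. A step does one of two things:*

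- *it certifies that no cycle has gradient below $-\frac14$ times its length; or*
- *it adds a circulation $\Delta$ of gradient $-\kappa\epsilon$ with $\sum\ell_e|\Delta_e|\le\epsilon$.*

*An arc is reported whenever $\ell_e$ times its unreported flow change reaches $\epsilon$. The amortized time is $R^{o(1)}$ per initial arc and per operation.*

**Theorem 3 [21,23].** *For an undirected network with $M$ edges and polynomial capacities, one can compute in $M\log^{O(1)}M$ time, with high probability, a laminar family of vertex sets of depth $O(\log M)$ with the following property. If a demand $d$ satisfies $|d(T)|\le\mathrm{cap}(T)$ for all sets $T$ of the family, where $\mathrm{cap}(T)$ is the capacity of the cut, then $d$ can be routed with congestion $\log^{O(1)}M$. The routing takes the same time.*

## 3 Properties of Nearly Optimal Solutions

Fix an integral *base* solution $(x,y_0)$ of gap $g\le n/r^C$, where $r$ is a level. Here $\delta\le 1/(100(\omega+2))$ is a power of $1/2$, and $A\ll B\ll C$ are large absolute constants, chosen in this order. We assume $r^\delta\ge\sigma$ and put
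$$\eta=r^{-\delta/8},\qquad \tau=r^{-B},\qquad q=\min(r^\delta,r_*).$$

In this section and in Sec. 4.3, flows and potentials are measured relative to the base, and $c$ denotes the base reduced cost. Let $F_P$ be the set of flows $f$ in $N_P$ with $|x_e+f_e|\le u_e$. Write
$$c^y(f)=c(f)+\langle y,\partial f\rangle,\qquad \mathcal L_P(y)=\min_{f\in F_P}c^y(f)\le0 .$$
For any partition into patches or single arcs, a circulation $f$ and optimally extended terminal potentials $y$ have gap $c(f)-\sum_P\mathcal L_P(y)$.

**Discs and tubes.** We first simplify the topology of the patches.

**Lemma 2.** *In $O(n/r^{\delta/2})$ time, the level-$r$ patches can be partitioned into the following unions of level-$r^\delta$ patches:*

- discs*, which have one hole and $O(n/r^\delta)$ terminals in total;*
- *$O(n/\sqrt r)$* tubes*, each with at most $\omega$ holes and $O(r^{3\delta})$ terminals;*
- *a leftover with $O(n/r^\delta)$ triangles.*

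*Proof.* Level-$r$ patches with fewer than $r^{1/4}$ triangles go to the leftover. In any other patch $P$, call the level-$r^\delta$ patches *cells*, and let $l=\lceil|P|/r^{2\delta}\rceil$. A *chain* is a sequence of cells in which consecutive cells share a vertex.

Start with the holes as *obstacles*. While a chain of at most $3l$ cells joins two obstacles, move it to the leftover and merge them. Then grow a breadth-first ball of cells around each obstacle, stopping at the smallest of its first $l$ layers. The balls are disjoint, and their last layers have $O(r^{2\delta})$ cells.

The remaining cells form patches with $O(r^{3\delta})$ terminals each. Every boundary walk of such a patch lies on one ball and separates the sphere, so these patches and the balls form a tree under incidence. At most $\omega-1$ of the patches touch more than one ball. They are the tubes.

For each tube and each ball that it touches, move to the leftover a chain of at most $l$ cells from the obstacle to the tube. The union of the obstacles, chains, and tubes is now connected. Hence all other cells form patches with one hole. The chains contain $O(|P|/r^\delta)$ triangles, and the bounds follow. ∎

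A disc or tube is *clean* if its arcs contribute zero to the gap and have $|c_e|\le r^A$. By F1, at most $g+O(n/r^A)$ of them are not clean.

In a clean part all residual arcs have non-negative cost. An arc or a flow is *tight* if its cost is zero. We use two plane digraphs:

- The residual graph of $N_P$, with costs as lengths. Its distances are denoted by $\mathrm{dist}$.
- The graph $\Gamma_P$ of triangle sides on the surface of $P$. The length of a directed side is the residual capacity of the arc crossing it if that arc is tight, and zero otherwise. Its distances are denoted by $D$.

Boundary heights extend to a tight flow in $F_P$ if and only if $h(j)-h(i)\le D(i,j)$ for all $i,j$. Also, $\mathcal L_P(y)=0$ if and only if $y(b)-y(a)\le\mathrm{dist}(a,b)$ for all terminals $a,b$.

A *reference* for $P$ consists of integral boundary heights $h^\circ$ and integral terminal potentials $y^\circ$ that satisfy these inequalities, where $y^\circ$ has range at most $r^A$. Let $f^\circ$ be a tight flow with boundary heights $h^\circ$, and write $c^\circ=c^{y^\circ}$. The *reduced distances* are
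$$\lambda(i,j)=D(i,j)+h^\circ(i)-h^\circ(j)\qquad\text{and}\qquad\lambda(a,b)=\mathrm{dist}(a,b)+y^\circ(a)-y^\circ(b).$$
They are non-negative integers.

**Estimating distances.** Mozes and Wulff-Nilsen [20] show that the distance from one face to another is the minimum of the distances in two *incisions* of the graph. These are obtained by cutting along the leftmost or the rightmost path of a shortest-path tree between the faces. In an incision the two faces become one.

**Lemma 3.** *In $n/\log^{\Omega(1)}n$ expected time we can preprocess the clean parts with the following result.*

- *Each of the two digraphs of a part, and each of their incisions, is represented by a digraph on a subset of its vertices. The subset contains the boundary vertices, and distances are preserved. The subsets have total size $O(n/\sqrt q)$.*
- *Dijkstra's algorithm runs on the subgraph induced by any set $U$, with any feasible potential and any initial labels, in $|U|\log^{O(1)}r$ time.*

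*Within the same time bound, references that belong to a solution of gap at most $n$ can be extended to an integral solution with the same gap.*

The proof is in Appendix A. One run of Dijkstra's algorithm extends a reference to a feasible potential, so we can work with reduced distances. Let $L=\Theta(\log r)$, and call $0,1,2,4,\dots,r^{A+2}$ the *scales*.

**Lemma 4.** *Let $1,\dots,k$ be boundary vertices in their order along a face. In time $\log^{O(1)}r$ per vertex of the representation we can compute the following.*

*(a) For each scale $s$ and each $j$, an index $\mathrm{first}_s(j)$ such that $\lambda(\mathrm{first}_s(j),j)\le Ls$, and $\mathrm{first}_s(j)\le i$ whenever $\lambda(i,j)\le s$. The same holds with the order, the arcs, or both reversed.*

*(b) Step functions $\varphi_i,\psi_j$ with $O(\log r)$ steps such that $\tilde\lambda(i,j)=\varphi_i(j)+\psi_j(i)$ satisfies $\lambda\le\tilde\lambda\le4L\lambda$.*

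*Proof.* (a) For scale $0$ we run the following procedure with $s=1/(2L)$ and use integrality.

A subproblem has an interval of sources and a vertex set $U$. Compute the distances in $U$ from the first half of the sources. Choose $t\in\{s,2s,\dots,Ls\}$ so that the fewest vertices have distance in $(t-s,t]$. Every vertex at distance at most $t$ records its nearest source. Recurse on the first half with the vertices at distance at most $t$, and on the second half with the vertices at distance more than $t-s$. A single source is recorded by all vertices within distance $s$. Finally, $\mathrm{first}_s(j)$ is the least source recorded by $j$.

The total size grows by a factor at most $1+1/L$ per level of recursion, and hence by a constant factor overall.

Consider a path of length at most $s$ from $i$ to $j$ inside $U$. If $i$ is in the first half, the path survives in the first subproblem. Otherwise either $j$ records a source smaller than $i$, or all vertices of the path have distance more than $t-s$ and it survives in the second subproblem.

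(b) Let $\mathrm{last}_s(i)$ be the analogous label for the largest target of $i$. For $i<j$, let $\varphi_i(j)/L$ be the least scale with $\mathrm{last}_s(i)\ge j$, and let $\psi_j(i)/L$ be the least scale with $\mathrm{first}_s(j)\le i$. Both scales are at most $2\lambda(i,j)$.

The paths from $\mathrm{first}(j)$ to $j$ and from $i$ to $\mathrm{last}(i)$ have interleaved ends, so they meet. Exchanging their tails gives $\lambda(i,j)\le\tilde\lambda(i,j)$. The case $i>j$ is symmetric. ∎

For a tube, we apply Lemma 4 to every hole and every incision and obtain estimates $\tilde\lambda$ for all pairs. With the zero reference, we also find the pairs with $\mathrm{dist}=0$ and those with $D=0$.

**Models.** A *model* of $P$ is a network containing the terminals of $P$. Each arc has a cost and an interval of allowed flow values, which contains $0$ and has length $O(r)$. Some arcs with lower bound $0$ are *watched*, and $w(z)$ is the total flow of $z$ on them. There may also be *side constraints* $a_i\cdot z\le b_i$, with $b_i\ge0$ and coefficients at most $r^{O(1)}$ in absolute value.

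A flow within the intervals is *admissible* if it satisfies the side constraints. It is *safe* if it violates each of them by at most $1$ and carries at most $\tau$ on each watched arc.

The *width* $W_i\ge1$ of a side constraint is an upper bound on $\sum_e|a_{ie}z_e|$ over all flows within the intervals that violate it by at most $1$. Let $n_e$ be the number of side constraints containing the arc $e$, and let $\nu_i$ be the sum of $n_e$ over the arcs of constraint $i$. The *size* of the model is its number of arcs plus $\eta^{-4}\sum_i\nu_iW_i^2$.

Put $\alpha=\Theta(\log^2r)$, with a large constant.

**Lemma 5.** *Given references for the clean parts, models with the following properties can be built in $O(\eta^2n)+(n/\sqrt q)\log^{O(1)}r$ time.*

**M1** *Their total size is $O(\eta^2n)$.*

**M2** *Every flow within the intervals has non-negative cost. Let $z$ be safe, with net flow at most $\tau$ through each hole. Then there is $f\in(1+\eta)F_P$ with $\partial f=\partial f^\circ+\partial z$ and $c(f)\le\mathrm{cost}(z)$, and it can be found directly. On every arc, $f$ is within $\tau^{2/3}$ of a balanced tight flow in $(1+\eta)F_P$. The boundary heights of that flow can be computed to within $\tau^{2/3}$, in $O(\eta^2n)$ time for all parts together.*

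**M3** *For each integral balanced $f\in F_P$ there is an admissible $z$ with $\partial z=\partial(f-f^\circ)/\alpha$ such that*
$$\mathrm{cost}(z)+2\tau w(z)+\langle y^\circ,\partial z\rangle\le
\begin{cases}\bigl(c^\circ(f)-c^\circ(f^\circ)\bigr)/\alpha&\text{if $f$ is tight,}\\ c^\circ(f)-c^\circ(f^\circ)/\alpha+\eta\,c(f)&\text{otherwise.}\end{cases}$$

*Proof.* The model has a *detour layer* and a *tight layer*, which share only the terminals.

**Step 1: hubs.** Number the $k$ terminals of a disc along its boundary. Suppose that every terminal comes with a partition of the other terminals into $\log^{O(1)}r$ dyadic intervals, in its role as a source, and with another such partition in its role as a sink.

Create a hub for each needed pair $(X,Y)$ of dyadic intervals. Add an arc $a\to(X,Y)$ if $a\in X$ and $Y$ is in the source partition of $a$. Add an arc $(X,Y)\to b$ if $b\in Y$ and $X$ is in the sink partition of $b$. These $k\log^{O(1)}r$ arcs connect every pair $a\ne b$ through a hub. Each arc identifies, up to an interval of its terminal's partition, the other end of every path using it.

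**Step 2: the detour layer.** For a disc, take partitions that refine the steps of $\varphi_a$ and $\psi_b$ in the residual graph. An arc leaving $a$ is watched and costs $\varphi_a-y^\circ(a)$. An arc entering $b$ costs $\psi_b+y^\circ(b)$. Arcs of infinite cost are omitted. For a tube, use one watched arc for each pair with a finite estimate.

In both cases, going from $a$ to $b$ costs $\tilde\lambda(a,b)+y^\circ(b)-y^\circ(a)\ge\mathrm{dist}(a,b)$. A safe flow sends at most $r^2\tau\ll\eta$ through this layer. That amount can follow shortest residual paths at no greater cost, and it stays in $(\eta/2)F_P$.

**Step 3: the tight layer of a disc.** For an interval $I$ of terminals, the reduced distances in $\Gamma_P$ between its two end vertices are the minimum cut capacities $\mathrm{out}(I)$ and $\mathrm{in}(I)$ of the tight residual network of $f^\circ$. A vector $d$ with sum zero can be routed in this network if and only if $-\mathrm{in}(I)\le d(I)\le\mathrm{out}(I)$ for all $I$. Number the boundary vertices so that $I=\{i+1,\dots,j\}$ has ends $i$ and $j$, and say that $\mathrm{out}(I)=\lambda(i,j)$.

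For each dyadic interval $J$ and each scale $s$, find the least $j\ge\max J$ with $\mathrm{first}_s(j)<\min J$. Require that at most $Ls/\alpha$ units go from $J$ to terminals beyond $j$. Add the three symmetric families, which bound the flow from $J$ to the left and the flow into $J$ from either side.

Each terminal is involved in $O(\log^2r)$ thresholds. So in a hub network of cost zero these requirements are upper bounds on sums of non-negative arc flows. For $s=0$ we delete the arcs. Otherwise we scale the constraint to have right side $1$, and its width is $2$.

If $f\in F_P$ is tight, the path decomposition of $(f-f^\circ)/\alpha$ satisfies these constraints. Indeed, the constrained paths leave an interval $I\supseteq J$ with $\mathrm{out}(I)\le Ls$.

Conversely, let $z$ be safe, let $I=\{i+1,\dots,j\}$, and let $s$ be the least scale with $s\ge\mathrm{out}(I)$. Then $\mathrm{first}_s(j)\le i$. So each of the $O(\log r)$ dyadic pieces of $I$ sends at most $2Ls/\alpha$ beyond $j$. The same holds to the left. By the choice of $\alpha$, at most $\mathrm{out}(I)$ leaves $I$, and likewise at most $\mathrm{in}(I)$ enters it. The flow of this layer can therefore be added to $f^\circ$ within $F_P$.

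**Step 4: the tight layer of a tube.** Use an arc of cost zero for each pair with $\mathrm{dist}(a,b)=0$. Express $\partial f^\circ$ as a non-negative flow on these arcs, and take its negative as their lower bounds.

A *tour* is a cyclic sequence of pairs $(i_1,j_1),(i_2,j_2),\dots$ of boundary vertices in which $j_t$ and $i_{t+1}$ lie on the same hole and no hole is used twice. Partial sums of a boundary vector define heights along each hole, up to one *offset* per hole. The sum $\sum_t(h(j_t)-h(i_t))$ does not depend on the offsets.

For each tour, require that this sum, taken for the flow of this layer, be at most $\sum_t\tilde\lambda(i_t,j_t)/\alpha$. Multiply the constraint by $\eta^{-2}$. If $f$ is balanced and tight, then $(f-f^\circ)/\alpha$ satisfies these constraints, because $\lambda\le\tilde\lambda$.

Conversely, let $z$ be as in M2, and let $d$ be $\partial f^\circ$ plus the boundary vector of this layer. Define $U(i,j)=0$ if $D(i,j)=0$. Otherwise put
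$$U(i,j)=h^\circ(j)-h^\circ(i)+\tilde\lambda(i,j)/\alpha+\eta^2 .$$
Since $\tilde\lambda/\alpha\le\lambda$, we have $U\le(1+\eta^2)D$.

By safety, the heights of $d$ satisfy $\sum(h(j_t)-h(i_t))\le\sum U(i_t,j_t)$ on every tour that has a pair with $D>0$. On the other tours they do so up to $r^{O(1)}\tau$, because $d$ is nearly balanced and can be routed along tight residual arcs when capacities are ignored. Solving a system of difference constraints, we find offsets with $h(j)-h(i)\le U(i,j)+r^{O(1)}\tau$ for all pairs.

Extending these heights by shortest paths gives a balanced tight flow $f'\in(1+\eta^2)F_P$ whose boundary vector is within $r^{O(1)}\tau$ of $d$. Hence $d$ satisfies every cut condition of positive capacity in $(1+\eta/2)F_P$. It also satisfies those of capacity zero, by the choice of the arcs. So $d$ is the boundary vector of a tight flow in $(1+\eta/2)F_P$. Decompose the difference between this flow and $f'$ and discard the cycles. The result is such a flow within $r^{O(1)}\tau$ of $f'$.

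**Step 5: the properties.** Steps 2–4 give M2.

A disc with $k$ terminals has size $k\eta^{-4}\log^{O(1)}r$, and a tube has size $O(r^{1/4}\eta^{-8})$. Since $r^{-\delta}=\eta^8$, Lemma 2 gives M1.

For tight $f$, M3 follows from Steps 3 and 4. Otherwise $c(f)\ge1$. Send $-f^\circ/\alpha$ through the tight layer, and send the $O(r)$ paths of $f$, scaled by $1/\alpha$, through the detour layer. Their estimates sum to at most $4L\,c^\circ(f)\le\alpha\,c^\circ(f)$, and $2\tau w(z)\le\eta\le\eta\,c(f)$. ∎

The *explicit* model of a patch is $N_P$ itself, with the intervals of $(1+\eta)F_P-f^\circ$, widened by a tiny amount $\zeta$. To *expand* a part is to replace its model from Lemma 5 by the explicit one.

## 4 Drawing Algorithm

Sec. 4.1 shows how to optimize over a collection of models. Sec. 4.2 computes a first base solution. Sec. 4.3 reduces its gap and proves Theorem 1.

### 4.1 Combining the Models

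Applying Theorem 2 to the whole network would cost a factor $n^{o(1)}$, which is more than the models save when $r$ is small. We therefore apply it to regions of size $r^{O(1)}$. In the next lemma, $\eta$, $q$, and $g$ need not have the values of Sec. 3.

**Lemma 6.** *Let $q\le r$ be levels with $q\le r_*$. Let $1/r\le\eta\le r^{-\Omega(1)}$, $\ n/r^{O(1)}\le g\le n$, and $\zeta\ge r^{-O(1)}$. Partition $H$ into patches, each a union of level-$q$ patches inside a level-$r$ patch, and give each of them a model. Assume the following.*

- *The total size is $O(\eta^2n)$, and the absolute costs sum to $nr^{O(1)}$.*
- *Any choice of flows within the intervals has total cost at least $-O(g)$.*
- *Watched arcs and side constraints occur only in models of Lemma 5, in the setting of Sec. 3.*

*After $O(n)$ preprocessing, done only once, the following takes $O(n/\sqrt q+n/r_*^{1/4})+\eta n\,r^{o(1)}$ time. We expand at most $n/r^{C/2}$ parts and compute safe flows $z_P$, vectors $d_P$ with sum zero, and a potential $y$, such that:*

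**S1** *$\|d_P-\partial z_P\|_1\le\zeta$, and the vectors $d_P$ cancel at every terminal.*

**S2** *$\sum_P\mathrm{cost}(z_P)\le\sum_Pm_P+O(\eta g)$, where $m_P\le0$ is the minimum of $\mathrm{cost}(z)+2\tau w(z)+\langle y,\partial z\rangle$ over the admissible flows $z$. Here each arc of an explicit model may be counted as a separate patch.*

*Proof.* Put $m=\eta^2n$ and $\mu=g/(\eta n)$. Note that $\log n=r^{O(1)}$. Choose a sufficiently small $\xi=r^{-O(1)}$, and then a sufficiently large level $R=r^{O(1)}$ with $R\ge\max(r,r_*)$.

**Step 1: regions.** The *regions* are the level-$R$ patches. If $R\ge n$, there is one region and no coupling is needed.

Otherwise replace every level-$r_*$ patch by a star of unit capacity on its terminals. In the preprocessing, apply Theorem 3 to the union of these stars, obtaining a family $\mathcal T$.

The network of a region is the union of its models, with private copies of the terminals of the region. Attach to these copies the inclusion tree of the sets $T\in\mathcal T$ that separate them. Tree arcs have no cost and no bounds. In a circulation, the arc of $T$ carries the net amount that enters the region at terminals in $T$.

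Let $d(v)$ be the sum of the amounts entering the two regions at a terminal $v$. For each $T$, add the two *coupling constraints* $\pm d(T)/\mathrm{cap}(T)\le0$, written in terms of the tree arcs.

Patches are connected, so any model flows of a region can be routed in its stars with congestion $r^{O(1)}$. This bound does not depend on $\xi$ or $R$. A region that has an arc for $T$ contains an edge of the cut of $T$. Thus a coupling constraint has width $r^{O(1)}$ and $\nu_i\le2\,\mathrm{cap}(T)$, and these $\nu_i$ sum to $O(n\log n/\sqrt R)$.

**Step 2: the potential function.** List the interval bounds, side constraints, and coupling constraints as $a_i\cdot z\le b_i$, with slacks $s_i=b_i-a_i\cdot z$. Give them parameters as follows.

| constraint | $\xi_i$ | $\theta_i$ | $w_i$ |
|---|---|---|---|
| bound | $\xi$ | $1$ | $1$ |
| side | $\eta$ | $\eta\xi_i/W_i$ | $\nu_i/\theta_i^2$ |
| coupling | $\xi$ | $\eta\xi_i/W_i$ | $\nu_i/\theta_i^2$ |

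By the size assumption and the choice of $R$, we have $\sum w_i=O(m)$.

Let $\beta_i(s)=-\ln(1+s/\xi_i)$ for $s\ge0$, and $\beta_i(s)=e^{-s/\xi_i}-1$ for $s<0$. The *price* of constraint $i$ is $\pi_i=-\beta_i'(s_i)$. It satisfies $\pi_is_i\le1$ and $\pi_i\xi_i\le1+\beta_i^+$. Define
$$\Phi(z)=\frac{\mathrm{cost}(z)+\tau w(z)}{\mu}+\sum_iw_i\beta_i(s_i),$$
$$\ell_e=\sum_i\theta_iw_i\pi_i|a_{ie}|+\frac\tau\mu\,[e\text{ is watched}]+\xi\Bigl(1+\frac{|c_e|}\mu\Bigr),$$
where $c_e$ is the cost in the model.

Start from $z=0$, where $\Phi=0$, and push flow around cycles in small steps. The *movement* of a step $\Delta$ is $\sum\ell_e|\Delta_e|$. Appendix B implements this descent with the following guarantees.

- Each step decreases $\Phi$ by $R^{-o(1)}$ times its movement.
- The time is $R^{o(1)}$ times the sum of $m$, the total decrease of $\Phi$, and the number of arc replacements.
- On termination, every circulation $\Delta$ of the regions satisfies
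$$\nabla\Phi\cdot\Delta+\tfrac12\sum_e\ell_e|\Delta_e|\ge0.\tag{1}$$

Expand a part as soon as a watched arc carries about $\tau/2$, or a side constraint is violated by about $1/2$. Its flow is converted by M2.

**Step 3: invariants.** We claim that at all times
$$|\Phi|=O(m/\eta),\qquad\sum_iw_i\beta_i^+=O(m/\eta),\tag{2}$$
and hence that bounds and coupling constraints are violated by only $O(\xi\log n)$. Since steps are small, we may assume the last statement with a larger constant.

We can *clip* $z$ into its intervals by deleting $\xi r^{O(1)}$ units of each model's flow from its decomposition into paths and cycles. For small $\xi$ this changes the cost by less than $g$. So the first term of $\Phi$ is at least $-O(g/\mu)=-O(m/\eta)$. Also, $\beta_i\ge-O(\log r)$. It remains to bound $\Phi$ from above, that is, to account for expansions.

By Theorem 3, the imbalance $d$ can be routed in the stars with congestion $\xi\log^{O(1)}n$. Spanning trees of the level-$q$ patches lift this routing to the terminals of our patches. This gives vectors $d_P$ as in S1. Cancelling vectors are balanced, so M2 applies to the clipped flow whenever we expand. The clipping error is routed within the widening $\zeta$.

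An expansion therefore raises $\Phi$ by at most $r^3$. Before it, the arcs of the part have had movement at least
$$\min\bigl(\tau^2/(3\mu),\ e^{1/(3\eta)}-1\bigr)\ge r^{2C/3}.$$
After $E$ expansions the total movement is at most $(m/\eta+Er^3)\,r^{o(1)}$. Hence $E\le n/r^{C/2}$. This proves (2) and the time bound for the descent. We output the clipped flows, which are safe, and the vectors $d_P$.

**Step 4: the potential $y$.** Let $z'$ be any circulation of the regions within the intervals. Apply (1) to $\Delta=z'-z$ and multiply by $\mu$. The terms contribute as follows.

- A bound contributes at most $2\mu$, because its slack under $z'$ is non-negative and $\pi_is_i\le1$.
- The watched arcs contribute at most $2\tau w(z')$, up to the clipping error.
- Any other constraint contributes at most
$$\mu w_i+\mu w_i\pi_i\Bigl(a_i\cdot z'-b_i+\theta_i\sum_e|a_{ie}|\,(|z_e|+|z'_e|)\Bigr).$$
- The last term of $\ell_e$ contributes $O(\mu m)$ in total.

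By (2),
$$\sum_i\mu w_i\pi_i\theta_iW_i=\mu\eta\sum_iw_i\pi_i\xi_i=O(\mu m)=O(\eta g).$$
This absorbs the terms with $|z_e|$, and also the terms with $|z'_e|$ in the coupling constraints. What remains of the coupling constraints is $\sum_v\phi(v)\,d'(v)$. Here $d'$ is the imbalance of $z'$, and $\phi$ is a potential on the terminals of the regions, determined by the prices. We obtain
$$\mathrm{cost}(z)-O(\eta g)\le\sum_P\Lambda_P(z'_P)+\langle\phi,d'\rangle,$$
where, with $i$ ranging over the side constraints of $P$,
$$\Lambda_P(z')=\mathrm{cost}(z')+2\tau w(z')+\sum_i\mu w_i\pi_i\Bigl(a_i\cdot z'-b_i+\theta_i\sum_e|a_{ie}z'_e|\Bigr).$$

Minimizing the right side is a separate minimum-cost flow problem in each region. Its optimal potentials extend $\phi$ to a potential $y$ for which the minimum equals $\sum_P\min(\Lambda_P+\langle y,\partial\,\cdot\rangle)$. For admissible flows, the sums over $i$ total at most $O(\eta g)$. This proves S2.

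By (2) and the bound on the costs, only a negligible number of regions have data larger than a suitable power of $R$. These are solved directly. The others are solved in almost-linear time, after their costs are rounded to multiples of $R^{-O(1)}$. ∎

### 4.2 Computing an Initial Solution

**Lemma 7.** *Let $r\le\log^{1/10}n$ be a level. An integral solution of gap $O(n/r^{1/100})$ can be computed in $O(n)$ expected time.*

*Proof.* Use the level-$r$ patches with the original costs, and put $\varepsilon=r^{-1/100}$. There are only $n^{o(1)}$ ways to choose a patch together with boundary data of $O(\log r)$ bits per terminal. So all computations inside a patch can be tabulated, to precision $r^{-O(1)}$.

Let $\chi(t)=\varepsilon\bigl(e^{(t-1)/\varepsilon^2}+e^{-(t+1)/\varepsilon^2}\bigr)$. Define the convex function
$$\Psi_P(d)=\min_{\partial f=d}\sum_e\bigl(c_ef_e+\chi(f_e/u_e)\bigr).$$
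We maintain cancelling vectors $d_P$, initially zero, and decrease $\Psi=\sum_P\Psi_P(d_P)$. Thus $|\Psi|=O(n)$, and the penalties $\chi$ sum to $O(n)$.

When $\Psi_P$ exceeds $r^3$, the patch becomes explicit. We store its flow and drop its penalty from then on. At that moment $\Psi_P\le 2r^3$ by (3) below, so the flow has $|f_e|\le(1+\varepsilon)u_e$. This happens to $O(n/r^3)$ patches per round.

In a round, a non-explicit patch is modeled by the tree of Theorem 3 for $N_P$, restricted to the terminals. The arc of a set $T$ has interval $\pm3\varepsilon^8\,\mathrm{cap}(T)$, and the terminal arcs have costs $\nabla\Psi_P(d_P)$. An explicit arc with flow $f_e$ gets the interval $\varepsilon^8(I_e-f_e)$, where $I_e$ is the convex hull of $[-u_e,u_e]$ and $f_e$.

A flow $z$ in a tree can be routed in $N_P$ with congestion $\varepsilon^7$. We have $|\chi'|\le\varepsilon^{-2}\chi$ and $\chi''=\varepsilon^{-4}\chi$. So, with $Z_P$ denoting $|P|$ plus the current penalty of $P$,
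$$|\mathrm{cost}(z)|=O(\varepsilon^5Z_P),\qquad\Psi_P(d_P+\partial z)\le\Psi_P(d_P)+\mathrm{cost}(z)+O(\varepsilon^{10}Z_P).\tag{3}$$

Apply Lemma 6 with $q=r$, $\eta=r^{-1/5}$, $g=\varepsilon^5n$, and a negligible $\zeta$. If the returned cost is below $-\varepsilon^9n$, add the returned vectors to the $d_P$, and update the explicit flows. By (3), $\Psi$ decreases by $\Omega(\varepsilon^9n)$. Hence there are $O(r^{0.09})$ rounds, each taking $n\,r^{-1/5+o(1)}$ time.

Consider the last round, and let $f'$ be any flow in $N_P$ with $|f'_e|\le u_e$. Then $\varepsilon^8(\partial f'-d_P)$ can be routed in the model. By convexity,
$$m_P\le\varepsilon^8\bigl(c\cdot f'+O(\varepsilon|P|)-\Psi_P(d_P)+\langle y,\partial f'-d_P\rangle\bigr).$$
By S2, $\sum m_P\ge-2\varepsilon^9n$. Choose each $f'$ to minimize $c\cdot f'+\langle y,\partial f'\rangle$, and sum. It follows that the dual value of $y$ is at least $\Psi-O(\varepsilon n)$.

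The current circulation costs at most $\Psi$. Divided by $1+2\varepsilon$, it is feasible and forms with $y$ a solution of gap $O(\varepsilon n)$.

Compute its heights on the patch boundaries from the tables, round as in F2, and complete every patch optimally by table lookup. By F1, only $O(n/r^A)$ patches have potentials of range above $r^A$, and these are completed directly. By Markov's inequality the gap is $O(\varepsilon n)$ with constant probability. We repeat in case of failure. ∎

### 4.3 Reducing the Gap

We return to the setting of Sec. 3. A *coarse solution* is an integral solution that is represented by references on some clean parts, called *compressed*, and explicitly on all other arcs. A compressed part has $c(f^\circ)=\mathcal L_P(y^\circ)=0$, so the gap can be computed from the explicit arcs.

**Lemma 8.** *Consider a coarse solution with gap $g'\le10g$ and $O(\eta^2n)$ explicit arcs. In expected time*
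$$(n/\sqrt q)\log^{O(1)}r+O(n/r_*^{1/4})+\eta n\,r^{o(1)}$$
*we can compute a coarse solution with expected gap at most $(1-1/\alpha)g'+O(\eta g)$. The expected number of new explicit arcs is $O(n/r)$.*

*Proof.* Apply Lemma 6, with $\zeta=\tau g/n$, to the models of Lemma 5 and the explicit models. Its cost assumption holds by M2, since $c(f^\circ)\le g'$ and $\sum_P\mathcal L_P(0)=-g$. Let $v$ be the total cost that it returns.

**Step 1: a better fractional solution.** By M2 and S1, there is a circulation that lies in $(1+\eta)F_P$, up to $2\zeta$, in every patch, and costs at most $c(f^\circ)+v+O(\eta g)$. Divide it by $1+\eta$, and then scale the total flow, including the base, by $1-3\zeta$. This gives a feasible circulation $\bar f$ with
$$c(\bar f)\le c(f^\circ)+v+O(\eta g).$$

Put $y'=y^\circ+(y-y^\circ)/\alpha$ and $\bar y=y'/(1+\eta)$. Let $P$ be a compressed part or an explicit arc, and let $G_P=c^\circ(f^\circ)-\mathcal L_P(y^\circ)$. Then $\sum G_P=g'$.

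Let $f\in F_P$ be integral, and balanced if $P$ is compressed. Explicit arcs satisfy the first case of M3 for every $f$. Insert the flow of M3 into the definition of $m_P$. In the first case we get
$$c^{y'}(f)-c^{y'}(f^\circ)\ge m_P-(1-1/\alpha)\bigl(c^\circ(f^\circ)-c^\circ(f)\bigr).$$
In the second case we get
$$c^{y'}(f)-c^{y'}(f^\circ)\ge m_P-(1-1/\alpha)\,c^\circ(f^\circ)-\eta\,c(f).$$
Both $c^\circ(f^\circ)-c^\circ(f)$ and $c^\circ(f^\circ)$ are at most $G_P$. So in both cases
$$(1+\eta)\,c^{\bar y}(f)\ge c^{y'}(f^\circ)+m_P-(1-1/\alpha)G_P+\eta\,\mathcal L_P(0).\tag{4}$$

The balanced flows in $F_P$ form an integral polytope, so (4) holds for all of them. By linear programming duality, we can add a constant to $\bar y$ inside each hole of a tube $P$ so that $\mathcal L_P(\bar y)$ equals the minimum over the balanced flows. This does not affect the value of any other part.

Sum (4), and use S2 and $\mathcal L_P\le0$. After these shifts,
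$$\sum_P\mathcal L_P(\bar y)\ge c(f^\circ)+v-(1-1/\alpha)g'-O(\eta g).$$
So $(\bar f,\bar y)$ has gap at most $(1-1/\alpha)g'+O(\eta g)$.

**Step 2: bad parts.** Call a compressed part *bad* if, before the shifts, $\bar y$ has range above $r^A/2$ on its terminals or violates some inequality $\bar y(b)-\bar y(a)\le\mathrm{dist}(a,b)$ by more than $3\tau$. One run of Dijkstra's algorithm tests this.

A unit of flow on a detour path is admissible. Hence $y'$, and with it $\bar y$, violates these inequalities by at most $2\tau-m_P$. As $\sum|m_P|=O(g)$, at most $O(g/\tau)$ parts have a violation above $3\tau$.

In any other tube, $\mathcal L_P(\bar y)\ge-O(r\tau)$. As a function of the $O(1)$ shifts, $\mathcal L_P$ is non-positive, concave, and piecewise linear, with integer slopes $O(r)$. By Hoffman's bound [14], the shifts can be chosen of size $r^{O(1)}\tau$. By F1, only $O(n/r^A)$ of the remaining parts have a large range.

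Consider a compressed part that is not bad. By the above and by M2, we know its boundary heights and potentials to within $\sqrt\tau$, including the offsets between its holes. The known labels are also within $\sqrt\tau$ of labels that satisfy the inequalities for $D$ and $\mathrm{dist}$. Exact offsets can be computed directly, but we cannot afford this for all tubes.

**Step 3: rounding.** We describe the rounding of the heights; potentials are treated in the same way. Removing the interiors of the compressed tubes leaves components, which we call *clusters*. Within a cluster the boundary labels are known exactly, up to an additive constant. Clusters and tubes form a tree. We process it from a root cluster, whose shift $t$ is uniform.

Suppose that the shift has been chosen on one hole of a compressed part. Call the part *critical* if it is bad, or if one of its approximate shifted labels is within $2\sqrt\tau$ of an integer. The latter has probability $O(r\sqrt\tau)$.

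For a critical part, compute the exact offsets directly. For any other part, the approximations already determine the rounded labels. These labels satisfy the inequalities for $D$ and $\mathrm{dist}$, because rounding preserves difference constraints with integer bounds.

For each further hole of the part, choose the shift of its cluster uniformly among the shifts that reproduce the rounded labels on that hole. This shift is again uniform modulo one.

Every part and every explicit arc thus sees the same distribution as under a common shift, so F2 applies. Critical parts are completed optimally and become explicit. All others receive the rounded labels as references. The expected number of critical parts is $O(n\,r\sqrt\tau+g/\tau+n/r^A)$, which gives the stated bounds. ∎

**Proof of Theorem 1.** Build the instance of Lemma 1 and the patches, and do the preprocessing of Lemma 6. Choose the exponent of $\sigma$ so small that Lemma 7 gives an integral solution of gap at most $n/\sigma^{C/\delta}$.

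While the gap $g$ is positive, run the following *phase*. Let $r$ be the largest level with $r^C\le n/g$. Then $r^\delta\ge\sigma$ and $n/g<r^{2C}$. Apply Lemmas 2 and 3. Regard the base as a coarse solution in which all clean parts are compressed, with zero references. Apply Lemma 8 for $\lceil\alpha\ln(1/\eta)\rceil$ steps. Abort if the gap exceeds $10g$ or the number of explicit arcs exceeds $\eta^2n$.

In each step the expected gap grows by at most $O(\eta g)$. By the maximal inequality for non-negative supermartingales and Markov's inequality, we abort with probability at most $1/4$. The final expected gap, counted as zero after an abort, is $O(\alpha\eta g)$. So with probability at least $1/2$ we obtain gap at most $\sqrt\eta\,g$. We then extend the coarse solution by Lemma 3 and take it as the new base. Otherwise we repeat the phase.

A successful phase raises $n/g$ to a power $1+\Omega(1)$. The gap is an integer, so it is zero after $O(\log\log n)$ successful phases. Each phase takes $n/\log^{\Omega(1)}n$ expected time, and all phases together take $o(n)$.

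If the randomized construction of Theorem 3 fails, we restart when the running time exceeds a suitable multiple of $n$. Gap zero certifies the result, and Lemma 1 gives the drawing. ∎

## 5 Open Problems

Two questions remain. (i) Can Theorem 1 be proved by a deterministic algorithm, or by one that avoids word-level parallelism and has moderate constants? (ii) For a triconnected planar 4-graph, can the best external face also be found in linear time, as it can for degree three [7]?

## References

1. L. Chen, R. Kyng, Y. P. Liu, S. Meierhans, M. Probst Gutenberg. Almost-linear time algorithms for incremental graphs: cycle detection, SCCs, s-t shortest path, and minimum-cost flow. STOC 2024.
2. L. Chen, R. Kyng, Y. P. Liu, R. Peng, M. Probst Gutenberg, S. Sachdeva. Maximum flow and minimum-cost flow in almost-linear time. FOCS 2022.
3. K. E. Batcher. Sorting networks and their applications. AFIPS 1968.
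4. S. Cornelsen, A. Karrenbauer. Accelerated bend minimization. JGAA 16, 2012.
5. D. Das, E. Kipouridis, M. Probst Gutenberg, C. Wulff-Nilsen. A simple algorithm for multiple-source shortest paths in planar digraphs. SOSA 2022.
6. W. Didimo, M. Kaufmann, G. Liotta, G. Ortali. Computing bend-minimum orthogonal drawings of plane series-parallel graphs in linear time. Algorithmica 85, 2023.
7. W. Didimo, G. Liotta, G. Ortali, M. Patrignani. Optimal orthogonal drawings of planar 3-graphs in linear time. SODA 2020.
8. W. Didimo, G. Liotta, M. Patrignani. Bend-minimum orthogonal drawings in quadratic time. GD 2018.
9. S. Dong, Y. Gao, G. Goranci, Y. T. Lee, R. Peng, S. Sachdeva, G. Ye. Nested dissection meets IPMs: planar min-cost flow in nearly-linear time. SODA 2022.
10. J. Erickson, K. Fox, L. Lkhamsuren. Holiest minimum-cost paths and flows in surface graphs. STOC 2018.
11. J. Fakcharoenphol, S. Rao. Planar graphs, negative weight edges, shortest paths, and near linear time. JCSS 72, 2006.
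12. A. Garg, R. Tamassia. On the computational complexity of upward and rectilinear planarity testing. SIAM J. Comput. 31, 2001.
13. P. Gawrychowski, A. Karczmarz. Improved bounds for shortest paths in dense distance graphs. ICALP 2018.
14. A. J. Hoffman. On approximate solutions of systems of linear inequalities. J. Res. NBS 49, 1952.
15. H. Kaplan, S. Mozes, Y. Nussbaum, M. Sharir. Submatrix maximum queries in Monge matrices and partial Monge matrices, and their applications. ACM TALG 13, 2017.
16. P. N. Klein. Multiple-source shortest paths in planar graphs. SODA 2005.
17. P. N. Klein, S. Mozes, C. Sommer. Structured recursive separator decompositions for planar graphs in linear time. STOC 2013.
18. P. N. Klein, S. Subramanian. A linear-processor polylog-time algorithm for shortest paths in planar graphs. FOCS 1993.
19. G. L. Miller, J. H. Reif. Parallel tree contraction and its application. FOCS 1985.
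20. S. Mozes, C. Wulff-Nilsen. Shortest paths in planar graphs with real lengths in $O(n\log^2n/\log\log n)$ time. ESA 2010.
21. R. Peng. Approximate undirected maximum flows in $O(m\,\mathrm{polylog}(n))$ time. SODA 2016.
22. M. S. Rahman, T. Nishizeki. Bend-minimum orthogonal drawings of plane 3-graphs. WG 2002.
23. H. Räcke, C. Shah, H. Täubig. Computing cut-based hierarchical decompositions in almost linear time. SODA 2014.
24. R. E. Tarjan, U. Vishkin. An efficient parallel biconnectivity algorithm. SIAM J. Comput. 14, 1985.
25. J. Sherman. Nearly maximum flows in nearly linear time. FOCS 2013.
26. J. A. Storer. The node cost measure for embedding graphs on the planar grid. STOC 1980.
27. S. Subramanian. A fully dynamic data structure for reachability in planar digraphs. ESA 1993.
28. R. Tamassia. On embedding a graph in the grid with the minimum number of bends. SIAM J. Comput. 16, 1987.
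29. É. Tardos. A strongly polynomial algorithm to solve combinatorial linear programs. Oper. Res. 34, 1986.
30. M. Thorup. Compact oracles for reachability and approximate distances in planar digraphs. JACM 51, 2004.
31. Maximum flow and minimum-cost flow in near-linear time. arXiv:2612.21496, 2026.

# Appendix

## A Additional Material for Section 3

*Proof of Lemma 3.* Give missing residual arcs length $r^{2A}$. No scale is large enough to use them. They are not needed for extending potentials either: the base is a circulation, so every set of inner nodes is entered by a residual arc, and hence every node is reachable from a terminal.

We represent a digraph by the boundary-to-boundary distance tables of its level-$q$ patches. We use the following known fact [11,13,15,20]. When the boundary vertices of each piece lie on $O(1)$ faces, its table and those of its $O(1)$ incisions decompose into Monge blocks, with each vertex in logarithmically many blocks. Given constant-time access to the entries, Dijkstra's algorithm on a union of such blocks takes polylogarithmic time per vertex, including the construction of its search structures. Taking submatrices and adding potentials preserve the Monge property. So the same holds for any set $U$ and any feasible potential.

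**Computing the tables.** We store the base in packed arrays, with $O(\log\log n)$ bits per arc. Reduced costs above a large fixed power of $\log n$ go into a separate list. By F1, the patches containing such arcs are so few that we can treat them sequentially [16]. The clean parts are found by a word-parallel scan.

The other patches have $q\le\log^{O(1)}n$ and numbers of $O(\log\log n)$ bits; we record the number of missing arcs on a path as a separate leading coordinate. Klein and Subramanian [18] compute single-source shortest paths in planar digraphs with polynomially bounded integer lengths, in polylogarithmic time with linearly many processors. The multiple-source algorithm of [5] consists of logarithmically many rounds of single-source computations and tree contractions, on planar graphs of linear total size. It needs unique shortest paths, which the perturbation of [10] provides from subtree sizes in a dual spanning tree. The tree operations take polylogarithmic parallel time [19,24].

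So the tables of a patch are computed in polylogarithmic parallel time, with work nearly linear in the size of the patch and of its table. Simulating memory accesses by sorting networks [3] turns this into a Boolean circuit, larger by a factor $(\log\log n)^{O(1)}$. If the circuit uses random bits, we verify its shortest-path trees and repeat the patches that fail.

Group the patches by size and table size, up to a factor two. Evaluate the circuit on $\Theta(\log n)$ patches at once, one per bit position. The patches and the tables have total size $O(n)$. The time is therefore $n(\log\log n)^{O(1)}/\log n+O(n/\sqrt q)$.

**Incisions.** For each pair of holes of a tube, one run of Dijkstra's algorithm gives the distances from a vertex of the first hole to the boundary vertices of all level-$q$ patches. We break ties by the number of arcs.

Inside a patch, the shortest-path forest does not change if gaps between sorted boundary labels that exceed all local path lengths are shortened, as long as they still exceed them. This leaves $O(\log\log n)$ bits per label, so circuits compute all these forests. They also report how each forest connects the boundary vertices.

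From this summary of size $O(n/\sqrt q)$ we identify the leftmost and rightmost tree paths to the second hole. Circuits then cut the patches along them and compute the new tables. Each resulting component still has its boundary vertices on $O(1)$ faces.

**Extension.** A reference is extended by $v\mapsto\min_a(\mathrm{label}(a)+\text{distance}(a,v))$. For heights this gives a tight flow in $F_P$. For potentials it makes all residual reduced costs of the base non-negative, which attains $\mathcal L_P=0$.

We first extend to the boundaries of the level-$q$ patches by Dijkstra's algorithm, and then to their interiors by circuits. By F1, only a negligible number of patches have potentials of range above a large fixed power of $\log n$. These are treated sequentially. ∎

## B Additional Material for Section 4

*Implementation of the descent in Lemma 6.* Each region has its own copy of the data structure of Theorem 2, padded to at least $R^{1/4}$ arcs. If there is only one region, we take $R=n$. The gradient of an arc is the corresponding entry of $\nabla\Phi$. Lengths and gradients are computed from *recorded* prices. We perform steps in any region that has been updated since its last certificate.

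**Recorded prices.** Let $\epsilon_0$ be a small constant times $\kappa$, and let $\epsilon=\epsilon_0/10$. The *tolerance* of constraint $i$ is $\epsilon_0\theta_i\max(1/\pi_i,\xi_i)$.

The derivative of $\ln\pi_i$ with respect to $s_i$ is at most $\min(\pi_i,1/\xi_i)$ in absolute value. So changing $s_i$ by at most the tolerance changes $\pi_i$ by a factor $1\pm O(\epsilon_0\theta_i)$. If all slacks stay within their tolerances, every length and gradient is correct up to $O(\epsilon_0)\ell_e$. A single step changes each slack by at most a tenth of its tolerance.

Consequently, a step decreases $\Phi$ by at least $\kappa\epsilon/2$ and has movement $O(\epsilon)$. When all regions hold certificates, (1) holds for cycles, and hence for all circulations.

At every report of an arc $e$, we update the slacks of its two bounds. At every $n_e$-th report, we pass its flow to its side and coupling constraints. The changes not yet passed on alter $s_i$ by at most
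$$\sum_e|a_{ie}|\,\epsilon\,n_e/\ell_e\le\frac{\epsilon\,\nu_i}{\theta_iw_i\pi_i}=\frac{\epsilon\,\theta_i}{\pi_i},$$
which is at most a tenth of the tolerance.

When the known slack has moved by half its tolerance, we *refresh* the constraint. That is, we query its arcs, record the new price, and update their lengths and gradients. This takes $O(\nu_i)$ operations, with $\nu_i=1$ for a bound. Since the previous refresh, the terms of constraint $i$ in the lengths have accounted for movement
$$\Omega\bigl(\theta_iw_i\pi_i\cdot\text{tolerance}\bigr)=\Omega\bigl(\epsilon_0\nu_i\max(1,\pi_i\xi_i)\bigr).\tag{5}$$
So the number of operations is $R^{o(1)}$ per unit of movement. The recorded values are accurate enough to trigger the expansions.

**Large numbers.** Every length is at least $\xi$, and every gradient is at most $R^{O(1)}$ times the corresponding length. Lengths may, however, exceed the polynomial bound of Theorem 2.

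Fix sufficiently large powers $K_1\ll K_2\ll K_3$ of $R$. Arcs of length at least $K_3$ are kept out of the data structure. To *test* a region, use the Bellman–Ford algorithm to look for a simple cycle $Z$ whose gradient is below $-\frac1{16}\sum_{e\in Z}(\ell_e+K_2)$.

If there is one, push $R^{-O(1)}$ units around it, few enough to stay within all tolerances, and test again. The decrease of $\Phi$ is proportional to the movement, and it is at least $K_2/R^{O(1)}$. It pays for the $R^{O(1)}$ time of the test.

At the start, we test every region that has an arc of length at least $K_3$. By the bound on the costs, there are only $nR^{O(1)}/K_3$ of them. Later, whenever a price that is or was at least $K_1$ is refreshed, we test the regions of that constraint. By (5), the movement pays for these tests. Expansions only insert arcs with small data.

Between tests, the gradient and the length of any cycle change by at most $K_1R^{O(1)}\ll K_2$. On a cycle through an arc of length at least $K_3$, the added terms $K_2$ at most double the length. So at termination these cycles also have gradient at least $-\frac14$ times their length, as required for (1). ∎
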